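# Diffusion of Quantum Walks in Static Random Environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the walk $U_\omega=D_\omega S$ on $\mathbb Z^d$, $d\ge3$. Here $S$ is a symmetric, translation invariant unitary, and $D_\omega$ carries i.i.d. uniform phases that do not change in time. If one step of $S$ is sufficiently spread out, we prove quantum diffusion as $n\to\infty$ with all parameters fixed. The averaged position distribution obeys a central limit theorem, and the mean square displacement is asymptotic to a positive multiple of $n$. The result covers the kicked rotor with random phases at every sufficiently large kick strength.

## 1 Introduction

A quantum particle in a weak static random medium of dimension $d\ge 3$ is expected to diffuse for all time. For the Anderson model, linear growth of the mean square displacement is the third problem on Simon's list [Si].

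Diffusion is known when the randomness is refreshed in time [KS, J]. For static disorder it has been derived in scaling limits, where the time is tied to a vanishing coupling [ESY, BDH] or to a growing band width [EK, YYY]. At fixed parameters there is a quasi-diffusive bound for the $H^{2|2}$ sigma model [DSZ], and a recent preprint [O] asserts absolutely continuous spectrum for the Anderson model. That spectral property gives neither the diffusive exponent nor a limit law. We know of no earlier proof of a central limit theorem at fixed parameters for an i.i.d. lattice model of Anderson type with static disorder. We prove one for the unitary Anderson model.

We start from Joye and Merkli [JM]. They write a random quantum walk as $U_\omega=D_\omega S$ and use averages over single phases in two ways. For static phases these bound fractional moments of Green's function, which leads to localization in one dimension. For time dependent phases they reduce the motion to a classical random walk.

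We use the second mechanism for static phases. If the phases are inserted one site at a time, the transition probabilities between the remaining sites change, on average, exactly as the conductances of a classical network do when a node is eliminated. Interference enters only through a martingale, which we control on all scales. Rare regions where the control fails are set aside and treated later, using the fractional moment bound.

Several tools have precedents. Phase averaging at one site is akin to Büttiker's voltage probe [B]. Sabot [Sa] has drawn an analogy between Cauchy disorder and the $H^{2|2}$ model, and we claim no priority for the one-site identity in Lemma 2.3. Kyng and Sachdeva [KSa] analysed random Gaussian elimination as a matrix martingale. The treatment of sparse bad regions is in the spirit of [FS, BK].

## 2 Setup and Main Results

On $\ell^2(\mathbb Z^d)$ let $U_\omega=D_\omega S$, where $D_\omega={\rm diag}(e^{i\omega_x})$ and $S$ commutes with translations. Put
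$$P(x)=|S_{x0}|^2,\qquad \hat P(p)=\sum_xP(x)e^{ip\cdot x},\qquad \Sigma_0=\sum_xP(x)\,xx^T .$$
For a matrix $M$ write $M^q=e^{q\cdot X}Me^{-q\cdot X}$, with $X$ the position operator. A contraction has *range* $R$ if $\|M^q\|\le2$ for all real $q$ with $|q|\le1/R$.

**Assumptions:** For some $\gamma\in(0,1]$ and $W\ge1$:

**(a)** The $\omega_x$ are independent and uniform on $[0,2\pi)$.

**(b)** $S$ is unitary, $S^T=S$, and $S$ has range $W$.

**(c)** $P(x)\le W^{-\gamma}$ for all $x$, and $1-\hat P(p)\ge\gamma\min(1,W^2|p|^2)$ on $[-\pi,\pi]^d$.

Let $p_n(x)=\mathbb E|\langle x|U_\omega^n|0\rangle|^2$.

**Theorem 2.1 (Quantum diffusion).** *Let $d\ge3$ and assume (a), (b), (c) with $W\ge W_0(d,\gamma)$. There is a positive definite matrix $\Sigma$ such that, for all $q\in\mathbb R^d$,*
$$\lim_{n\to\infty}\sum_xp_n(x)e^{iq\cdot x/\sqrt n}=e^{-q\cdot\Sigma q/2},\qquad \lim_{n\to\infty}\frac1n\sum_xp_n(x)\,xx^T=\Sigma .$$
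*Moreover $\pm(\Sigma-\Sigma_0)\le2W^{-\gamma/36}\Sigma_0$.*

**Corollary 2.2.** *The conclusion holds for $S=\exp(iK\sum_{j=1}^d\cos p_j)$ whenever $d\ge3$ and $K\ge K_0(d)$.*

Indeed, (b) holds with $W=2dK$. Assumption (c) follows from $P(x)=\prod_jJ_{x_j}(K)^2$, the bound $|J_m(K)|\le CK^{-1/3}$, and $\hat P(p)=\prod_jJ_0(2K\sin(p_j/2))$.

**Remarks:**

1) This is the kicked rotor with random phases [FGP], that is, a lattice particle kicked periodically by one fixed i.i.d. potential. For unitary Anderson models with $S$ close to diagonal, dynamical localization holds instead [HJS].

2) If the phases were resampled at each step, $p_n$ would be the $n$-fold convolution of $P$, with diffusion matrix $\Sigma_0$.

3) The proof uses both uniformity of the phases and symmetry of $S$. It does not cover the self-adjoint Anderson model.

### 2.1 Structure of $U_\omega$

Let $M$ be a symmetric contraction on $\ell^2(V)$. The sites of $V$ are called *open*. To *close* $Y\subset V$ is to replace $M$ by
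$$M'=M_{V'V'}+M_{V'Y}\,\mathcal G_Y\,M_{YV'},\qquad \mathcal G_Y=(\bar D_\omega|_Y-M_{YY})^{-1},\quad V'=V\setminus Y, \tag{2.1}$$
provided $\mathcal G_Y$ is bounded.

For $\psi\in\ell^2(V')$ put $\psi_Y=\mathcal G_YM_{YV'}\psi$ and $\Psi\psi=(\psi,\psi_Y)$. Then $M\Psi\psi=(M'\psi,\bar D_\omega\psi_Y)$. So $M'$ is a symmetric contraction, and it is unitary if $M$ is. Closing $Y_1$ and then $Y_2$ is the same as closing their union, and
$$\mathcal G_{Y_1\cup Y_2}=\mathcal G_1+\Psi_1\mathcal G_2\Psi_1^T,\qquad\Psi=\Psi_1\Psi_2. \tag{2.2}$$

To $M$ we attach conductances and a form on real functions,
$$c_{ab}=|M_{ab}|^2,\qquad\mathcal E_M(f)=\tfrac12\sum_{a,b}c_{ab}(f_a-f_b)^2 .$$
The *trace* $\mathcal E^{V'}(f)$ of a form is its infimum over all $\ell^2$ extensions of $f\in\ell^2(V')$.

**Lemma 2.3.** *Let $M$ be symmetric and unitary with $c_{jj}\le1/4$. Close $j$ with a uniform phase. Then $M'_{ab}=M_{ab}+\tau M_{aj}M_{jb}$, with $|\tau|\le2$ and $\mathbb E\tau=0$. Moreover $\mathcal E_{M'}=\mathcal E_M^{V\setminus j}+\mathcal N_j$, where the coefficient of every edge in $\mathcal N_j$ has mean zero and*
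$$|\mathcal N_j(f)|\le C\,\mathcal L_j(f),\qquad\mathcal L_j(f)=\min_{m\in\mathbb R}\sum_{a\ne j}c_{aj}(f_a-m)^2 .$$

**Proof.** Here $\tau=(e^{-i\omega_j}-M_{jj})^{-1}$. The geometric series gives $\mathbb E\tau=0$ and $\mathbb E|\tau|^2=1/\pi_j$, where $\pi_j=1-c_{jj}$. The trace has conductances $c_{ab}+c_{aj}c_{jb}/\pi_j$. Hence, with $s_a=M_{aj}$,
$$\mathcal N_j(f)=\sum_{a,b\ne j}\Big[{\rm Re}(\tau\bar M_{ab}s_as_b)+\tfrac12(|\tau|^2-\pi_j^{-1})|s_as_b|^2\Big](f_a-f_b)^2 .$$
Subtract $m$ from $f$ and expand the square. Symmetry and unitarity give $\sum_{b\ne j}\bar M_{ab}s_b=-M_{jj}\bar s_a$, and $|(sf)^T\bar M(sf)|\le\|sf\|^2$. So every term is $O(\|sf\|^2)$. ∎

## 3 Proofs

Constants $C$ depend only on $d$ and $\gamma$. We fix a small $\kappa=\kappa(d)>0$, set $\theta=5^{-d-2}$, and then take $W$ large.

If $M$ has range $R$, then $|M_{ab}|\le2e^{-|a-b|/R}$, and Schwarz's lemma gives $\|M^q-M\|\le3R|q|$. By the three lines theorem, a contraction with $\|M^q\|\le K$ for $|q|\le1/R$ has range $R\log_2K$, if $K\ge2$. Therefore
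$$\|\mathcal G_Y\|\le K\ \Longrightarrow\ \|\mathcal G_Y^q\|\le2K\text{ for }|q|\le\tfrac1{6KR},\ \text{ and $M'$ has range }CKR\log K. \tag{3.1}$$
We also use $|\mathcal E_{M+E}^{1/2}-\mathcal E_M^{1/2}|\le\mathcal E_E^{1/2}$ and
$$|E_{ab}|\le\sigma e^{-|a-b|/R}\ \Longrightarrow\ \mathcal E_E\le C\sigma^2R^{d+2}\mathcal E_S . \tag{3.2}$$

Let $\Theta=\sum_{n\ge0}P^{*n}$. Appendix A.1 shows that
$$\sup_x|\Theta(x)-\delta_{x0}|\le CW^{-\gamma},\qquad\Theta(x)\le CW|x|^{-1/5}. \tag{3.3}$$

Besides $V\subset\mathbb Z^d$ we allow a set $\partial$ of *terminals*, which are never closed. It is either empty or a second copy of $\mathbb Z^d$. Functions in $\ell^2(V)$ vanish on $\partial$.

**Lemma 3.1.** *Suppose $\mathcal E_M\ge(1-2\kappa)\mathcal E_S^V$ on $\ell^2(V)$. Then, for $w\ge0$,*
$$\sum_aw_af_a^2\le C\|w\|_\infty^{1/3}\|w\|_1^{2/3}\mathcal E_M(f). \tag{3.4}$$
*If $v\ge0$, and $\Theta(a-b)\le\mu$ for distinct $a,b$ in its support, then*
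$$\sum_{a,b}v_ac_{ab}v_b\le3\kappa\|v\|_2^2+\mu\|v\|_1^2 . \tag{3.5}$$
*In particular $c_{aa}\le3\kappa$ on $V$.*

**Proof.** By (c) and the Sobolev inequality, $\|f\|_6^2\le C\mathcal E_S(f)$. Hölder's inequality then gives (3.4). Every extension $\tilde v$ of $v$ satisfies
$$\mathcal E_S(\tilde v)\ge2\|v\|_2^2-\langle v,\Theta*v\rangle\ge(1-\kappa)\|v\|_2^2-\mu\|v\|_1^2 .$$
Since $\mathcal E_M(v)\le\|v\|_2^2-\sum v_ac_{ab}v_b$, (3.5) follows. ∎

### 3.1 Closing a finite set in random order

Put $I_a(E)=\sum_{b\in E\setminus a}c_{ab}^2$.

**Proposition 3.2.** *Let $\epsilon$ be small, $\ell\ge1/\epsilon$, $\log\ell\le\xi\le\epsilon^{-1/1000}$ and $\epsilon^{1.3}\le J\le2\epsilon$. Let $M$ be symmetric and unitary on $\ell^2(V\sqcup\partial)$, and let $h\in\ell^2(V\sqcup\partial)$ satisfy $|h|\le1$. Let $H\subset A\subset V$, where $H$ lies in a cube $B$ of side $4\ell$ and carries independent uniform phases. Assume:*

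* *(H1) $\mathcal E_M\ge(1-\kappa)\mathcal E_S^V$, and $\Theta(a-b)\le\epsilon^2$ for distinct $a,b\in A$.*
* *(H2) $c_{ab}\le\epsilon^{0.95}$ and $I_a(A)\le J$ for all $a\in V$, $b\in A\setminus a$.*
* *(H3) Either (α) $\partial=\emptyset$, $M$ has range $\ell^{1/4}$, and $\sum_{b\notin H}c_{ab}\ge\theta$ for $a\in H$; or (β) closing any subset of $H$ gives a matrix of range $\ell^{1/2}$.*

*Then one can close a random set $Y\subset H$, without looking at any other phase, so that $\mathbb P(Y\ne H)\le e^{-\xi}$ and the following hold for every outcome:*

1. *$|M'_{ab}-M_{ab}|\le\xi^3\sqrt J$ for $a,b\in V\setminus Y$.*
2. *$I'_a(A\setminus H)\le I_a(A\setminus H)+3\sqrt\kappa J$ for $a\in V\setminus Y$.*
3. *$\mathcal E_{M'}$ is the trace of $\mathcal E_M+\mathcal N$, where for $f\in\ell^2(V)$ and $s\in\mathbb R$*
$$|\mathcal N(f+sh)|\le\epsilon^{1/8}\mathcal R(f,s),\qquad\mathcal R(f,s)=\mathcal E_M(f)+s^2(\mathcal E_M(h)+\epsilon^{-1}).$$
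4. *In case (α), $\|\mathcal G_Y\|\le2\xi^5$.*

**Proof.** Time runs from $0$ to $\xi^2$ in ticks of length $1/|B|$. At each tick we pick a uniform site $j\in B$ and close it if it lies in the open part $H_t$ of $H$. Below, $M_t$ and $c_{ab}$ denote current values.

We use the matrix Freedman inequality [T]. It says that an $m\times m$ martingale started at $0$, with increments of norm at most $r$ and predictable row and column variations at most $v$, reaches norm $u$ with probability at most $2m\exp(-u^2/(2v+2ru/3))$.

Say that a process has *size* $\sigma$ if its jumps $\Delta_j$ on closing $j$ satisfy $\|\Delta_j\|\le\sigma$, and both $\sum_{j\in H_t}\mathbb E\Delta_j\Delta_j^*$ and $\sum_{j\in H_t}\mathbb E\Delta_j^*\Delta_j$ have norm at most $\sigma^2$. Its martingale part then exceeds $\xi^2\sigma$ with probability at most $2me^{-\xi^2/4}$.

We monitor at most $\ell^C$ processes of dimension at most $\ell^C$, and stop as soon as one martingale part exceeds its threshold. A process indexed by a site is dropped when that site is closed. Early stopping, or a site never being picked, has probability at most $e^{-\xi}$.

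Put $\bar\epsilon=\epsilon^{0.9}$. We show by induction over the ticks, including the last, that
$$c_{ab}\le\bar\epsilon\ \ (a\in V,\ b\in A\setminus a),\qquad\Phi_a\le2J,\qquad|\mathcal N|\le\epsilon^{1/8}\mathcal R,\qquad M_t\text{ has range }\ell^{1/2}.$$
In case (α) we also show $\|G\|\le\xi^5$ and $y_a\le0$. The quantities $\Phi_a$, $G$, $y_a$ are defined below. Since an overshoot is at most one increment, all martingale parts stay below twice their thresholds.

Only sites within distance $\ell$ of $B$ are monitored. By the range bound, the total change of all other entries is at most $e^{-\ell^{1/4}}$.

*The form.* Let $\mathcal N$ be the sum of the forms $\mathcal N_j$ produced so far. Each is independent of the values at $j$ and at previously closed sites. Hence $\mathcal E_{M_t}$ is the trace of $\mathcal E_M+\mathcal N$. It follows that Lemma 3.1 applies to $M_t$ and that $\mathcal E_{M_t}(f+sh)\le3\mathcal R$. Thus
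$$\mathcal L_j\le C\bar\epsilon^{1/3}\mathcal R,\qquad\sum_j\mathcal L_j\le2\mathcal E_{M_t}\le6\mathcal R .$$
Regard forms as operators in the inner product $\mathcal R$. The bound $\pm\mathcal N_j\le C\mathcal L_j$ implies $\mathcal N_j^2\le C\|\mathcal L_j\|\mathcal L_j$. So $\mathcal N$ has size $C\bar\epsilon^{1/6}$.

We monitor its restriction to edges within distance $\ell$ of $B$, which is a finite dimensional martingale. The remaining edges contribute at most $Ce^{-\ell^{1/4}}\mathcal R$, because $\|f+sh\|_\infty^2\le C\mathcal R$. This proves 3.

*Entries.* Let $w(t)=\min(\kappa^{1/4}e^{t/4},\xi^2)$ and
$$\Phi_a=I_a(A\setminus H)+w^2I_a(H_t).$$
The entry $(M_t)_{ab}$ is a martingale. It has size $C\sqrt J$, since $\sum_jc_{aj}c_{bj}\le(I_a(H_t)I_b(H_t))^{1/2}\le CJ$. This proves 1 and the bound on $c_{ab}$.

*The process $\Phi_a$.* Closing $j\ne a$ removes the term $b=j$. It changes every other $c_{ab}^2$ by
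$$4c_{ab}{\rm Re}(\tau\bar M_{ab}M_{aj}M_{jb})+O(c_{ab}c_{aj}c_{jb}+c_{aj}^2c_{jb}^2).$$
The vector $(c_{ab}M_{ab})_{b\in A\setminus a}$ has norm at most $\bar\epsilon$, and the rows of $M_t$ are orthonormal. By Bessel's inequality, $\Phi_a$ has size $C\xi^4\bar\epsilon^{3/2}$.

For the drift per unit time, removals and the growth of $w$ together contribute at most $-\frac12w^2I_a(H_t)$. The first term above has mean zero. We bound the triple products by (3.5). For $b\in H_t$ we use $v=c_{a\cdot}1_{H_t}$, and for $b\in A\setminus H$ we use $v=c_{a\cdot}(1_{A\setminus H}+w1_{H_t})$. In both cases the coordinate $a$ is omitted. The drift is then at most
$$-(\tfrac12-C_0\kappa)\,w^2I_a(H_t)+C_0\kappa\,\Phi_a/w+\epsilon^{1.7},$$
with $C_0$ an absolute constant. Since $\int dt/w\le5\kappa^{-1/4}$, Gronwall's inequality gives
$$\Phi_a(t)\le(\Phi_a(0)+\epsilon^{1.33})\exp(6C_0\kappa^{3/4}).$$
For small $\kappa$ this proves 2 and $\Phi_a\le2J$.

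*The resolvent, in case (α).* Let $Z$ equal $D_\omega$ on the sites closed so far and $0$ elsewhere. Put $G=(1-MZ)^{-1}M$, with $M$ the initial matrix. Then $G$ is symmetric, its block on the open sites is $M_t$, and its jumps are $\tau(Ge_j)(Ge_j)^T$.

Let $\chi$ project on the open sites. From $G=M(1+ZG)$ we get $G^*\chi G=1+2{\rm Re}(ZG)$. Hence $\|G\chi\|^2=\|\chi G\|^2\le3\xi^5$.

For $a\in H_t$ put $y_a=\langle Ge_a,\Omega Ge_a\rangle$, where $\Omega=1-\frac2\theta1_{V\setminus H}$. Initially $y_a\le-1$. As long as $y_a\le0$, unitarity of $M_t$ gives $\|Ge_a\|^2\le2/\theta$. So the martingale $G-M$ has size $C\xi^{5/2}$, and it acts between fixed spaces of dimension $|H|$. This gives $\|G\|\le C\xi^{9/2}\le\xi^5$.

The jump of $y_a$ is
$$2{\rm Re}\big(\tau G_{ja}\langle Ge_a,\Omega Ge_j\rangle\big)+|\tau|^2c_{aj}y_j .$$
The last term is nonpositive. The first defines a martingale of size $C(\bar\epsilon\xi^5)^{1/2}$, which we monitor. So $y_a$ stays negative.

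Finally $\mathcal G_Y=Z+ZGZ$ on $Y$. This proves 4, and the range bound follows from (3.1). ∎

### 3.2 Closing a small set with arbitrary phases

**Lemma 3.3.** *Let $M$ be a symmetric contraction on $\ell^2(V)$ of range $\ell^{1/2}$, with $\mathcal E_M$ within a factor $1\pm\kappa$ of $\mathcal E_S^V$. Let $\epsilon$ be small, $\ell\ge1/\epsilon$ and $K\ge2$. Let $F\subset V$, and suppose $|F|,\log K\le\epsilon^{-1/1000}$. Suppose that $c_{ab}\le2\epsilon$ whenever $b\ne a$ and $a\in V\setminus F$ is within distance $3\ell$ of $F$.*

*Then there is a set $Y\supset F$, chosen without looking at its phases, that lies within distance $\ell$ of $F$ and has $|Y|\le\epsilon^{-1/9}$, with the following property. Whenever $\|\mathcal G_Y\|\le K$, the rows of $M'-M_{V'V'}$ have norm at most $3\epsilon^{1/20}$, and*
$$|\mathcal E_{M'}-\mathcal E_M^{V'}|\le\epsilon^{1/70}\mathcal E_S .$$

**Proof.** Put $\Gamma_Y=1-M_{YY}^*M_{YY}+K^{-2}$, and for $a\notin Y$ put $l_a=M_{aY}\Gamma_Y^{-1}M_{aY}^*$. Start from $Y=F$ and, as long as possible, add the lexicographically first site with $l_a>\epsilon^{1/10}$.

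Such a site lies within $C\ell^{1/2}\log(K/\epsilon)$ of $Y$. So while $|Y|\le\epsilon^{-1/9}$, all added sites are within $\ell$ of $F$. By Fischer's inequality and the rank one determinant formula,
$$\det\Gamma_{Y\cup a}\le(1-l_a)\,g_a\det\Gamma_Y,\qquad g_a=1-c_{aa}+K^{-2}.$$
On the other hand, the block of $\Gamma_Y$ on $Y\setminus F$ differs from ${\rm diag}(g_a)$ by entries $O(\sqrt\epsilon)$, and its Schur complement is at least $K^{-2}$. Hence
$$\det\Gamma_Y\ge\tfrac12K^{-2|F|}\prod_{a\in Y\setminus F}g_a .$$
Since $\det\Gamma_F\le2^{|F|}$, the procedure stops after at most $C|F|\epsilon^{-1/10}\log K$ additions.

Let $E=M'-M_{V'V'}$ and $Q=M_{YY}$. The matrix
$$-Q^*+(1-Q^*Q)^{1/2}\mathcal G_Y(1-QQ^*)^{1/2}$$
is unitary, since it arises by applying (2.1) to the unitary dilation of $Q$. Also $M_{YV'}M_{YV'}^*\le1-QQ^*$. It follows that $\|\Gamma_Y^{1/2}\mathcal G_YM_{YV'}\|\le3$. So row $a$ of $E$ has norm at most $3\sqrt{l_a}\le3\epsilon^{1/20}$.

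Closing $Y\setminus F$ first gives $E=E_1+E_2$. The resolvent for $Y\setminus F$ has norm at most $2$. So the squared row norms of $E_1$ are $O(|Y|\epsilon)$, and their sum is $O(|Y|)$. The matrix $E_2$ has rank at most $|F|$ and norm at most $2$. So its squared row norms are $O(\epsilon^{1/10})$, and their sum is at most $4|F|$. By (3.4), $\mathcal E_E\le C|F|\epsilon^{1/30}\mathcal E_S$.

Finally, extending $f$ by zero on $Y$ and using (3.4),
$$0\le\mathcal E_M^{V'}(f)-\mathcal E_{M_{V'V'}}(f)\le\sum_{a\in V',\,b\in Y}c_{ab}f_a^2\le C|Y|\epsilon^{1/3}\mathcal E_S(f).$$
Together these give the form bound. ∎

The condition on $\mathcal G_Y$ will come from the fractional moment bound used in [HJS, JM]. For uniform phases on $Y$,
$$\mathbb P(\|\mathcal G_Y\|>K)\le C|Y|^2K^{-1/2}. \tag{3.6}$$
Indeed, $\zeta\mapsto(1-\zeta D_\omega Q)^{-1}$ has positive real part in the unit disc and equals $1$ at $0$. By Kolmogorov's theorem and polarization, its entries have bounded half moments on the circle. Rotation invariance of the phases gives (3.6).

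### 3.3 Reduction to finite volume

Call a matrix *negligible* if $|E_{ab}|\le\exp(-\ell^{1/4}-|a-b|\ell^{-3})$.

**Lemma 3.4.** *Let $M$ have range $R\le\ell^{1/2}$. Let the sets $Y_\alpha$ have mutual distances at least $3\ell$ and diameters at most $\nu\ell$, where $1\le\nu\le\ell$. Suppose $\|\mathcal G_{Y_\alpha}\|\le K$ with $2\le K\le e^{\ell^{1/4}}$. Let $M_\alpha$ result from closing $Y_\alpha$ alone, and let $\chi_\alpha$ be the indicator of the $\ell$-neighbourhood of $Y_\alpha$. Then $Y=\bigcup Y_\alpha$ can be closed, and on $V'$*
$$M'=M+\sum_\alpha\chi_\alpha(M_\alpha-M)\chi_\alpha+\text{negligible}.$$
*The matrix $M'$ has range $R'=C\min(KR,\ell^3)\log K$, and $\|\mathcal G_Y^q\|\le4K$ for $|q|\le1/R'$.*

*Suppose also that $\mathcal E_M$ is within $1\pm\kappa$ of $\mathcal E_S^V$, and that $|\mathcal E_{M_\alpha}-\mathcal E_M^{V\setminus Y_\alpha}|\le\delta\mathcal E_S$ with $1/\ell\le\delta\le 1$. Then $\mathcal E_{M'}$ is within $1\pm C\nu^d\delta$ of $\mathcal E_M^{V'}$.*

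**Proof.** For $|q|\le\ell^{-3}$ we have $\|\mathcal G^q_{Y_\alpha}\|\le2K$, while the off-diagonal blocks of $M^q_{YY}$ together have norm at most $e^{-\ell^{1/2}}$. A Neumann series, the exponential decay of $M$ and (3.1) give the first assertions.

For the forms, discard the negligible terms and the edges joining each $Y_\alpha$ to the complement of its neighbourhood. By (3.2) and the comparison with $\mathcal E_S^V$, the error is $O(\ell^{-1})\mathcal E_S$. The minimizations over different $Y_\alpha$ now decouple. So $\mathcal E_{M'}-\mathcal E_M^{V'}$ becomes a sum of forms $\mathcal N_\alpha$ with $|\mathcal N_\alpha|\le C\delta\mathcal E_S$. Each $\mathcal N_\alpha$ depends only on $f$ modulo constants in a cube $B_\alpha$ of side $C\nu\ell$.

By (b) and (c), $1-\hat P(p)\asymp\min(1,W^2|p|^2)$. Thus we can split $f=f_1+f_2$ with $W^2\|\nabla f_1\|^2+\|f_2\|^2\le C\mathcal E_S(f)$. Let $\zeta_\alpha$ be a cutoff equal to $1$ on $B_\alpha$ and supported in $2B_\alpha$. Let $m_\alpha$ be the mean of $f_1$ on $3B_\alpha$. Poincaré's inequality gives
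$$|\mathcal N_\alpha(f)|\le C\delta\,\mathcal E_S(\zeta_\alpha(f-m_\alpha))\le C\delta\big(W^2\|\nabla f_1\|_{3B_\alpha}^2+\|f_2\|_{3B_\alpha}^2\big).$$
The cubes $3B_\alpha$ overlap at most $C\nu^d$ times. Sum over $\alpha$ and minimize over extensions of $f$. ∎

### 3.4 The multiscale construction

Let $\epsilon_0=W^{-\gamma/3}$, $\beta_0=\log\log(1/\epsilon_0)$ and $\beta_{k+1}=\beta_k^2$. Set
$$\epsilon_k=\exp(-e^{\beta_k}),\qquad\xi_k=\exp(e^{\beta_k/2}),\qquad R_k=\exp\exp(\beta_k^{7/4}),\qquad\delta_k=\epsilon_k^{1/12}.$$
Let $\ell_k$ be the first power of two above $\exp\exp(\beta_k^{13/4})$. For any fixed $m$ and large $W$,
$$(\log R_{k+8})^m\le\xi_k,\quad\xi_k^m\le\epsilon_k^{-1}\le R_k,\quad R_k^m\le\xi_{k+1},\quad\epsilon_{k+1}^{-m}\le\ell_k,\quad\ell_k^m\le R_{k+1}.$$

The open sites are divided into an *active* set $A$ and a *frozen* set $F$. A state has *flatness* $\epsilon$ if $c_{ab}\le\epsilon$ for $a\in A$, $b\in V\setminus a$, and $\Theta(a-b)\le\epsilon^2$ for distinct active sites. A random set is *$(q,R)$-sparse* if any $m$ given points at mutual distances at least $R$ all belong to it with probability at most $q^m$.

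**Theorem 3.5.** *Starting from $M_0=S$ with all sites active, one can construct states $(V_k,F_k,M_k)$ by successive closings, so that:*

1. *The state has flatness $\epsilon_k$ and range $R_k$. The resolvent (2.1) of $S$ on the entire closed set satisfies $\|\mathcal G^q\|\le e^{R_k}$ for $|q|\le1/R_k$.*
2. *For $i\le k$, the form $\mathcal E_k=\mathcal E_{M_k}$ is within $1\pm\delta_i$ of $\mathcal E_i^{V_k}$.*
3. *$F_k$ is $(R_{k+6}^{-1},R_k)$-sparse.*
4. *Given the history of the construction, the active phases are uniform and independent of each other and of the frozen phases.*

*Each state is stationary and ergodic under a sublattice of finite index.*

**Proof.** The case $k=0$ follows from (3.3). We pass from $k$ to $k+1$ in three steps, writing $\ell=\ell_k$ and $\xi=\xi_k$. All rules are covariant under $8\ell\mathbb Z^d$ and use only i.i.d. input, which gives the last assertion.

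**Step 1: thinning.** Suppose the state has flatness $\epsilon\le\epsilon_k$ and range $R\ge\max(W,1/\epsilon)$. We describe an *epoch*, which improves the flatness to $\epsilon^{1.2}$.

Colour the cubes $\ell n+[-2\ell,2\ell]^d$ by $n$ mod $8$. A *pass* consists of one round for each colour. Suppose that at its start $A$ is $r$-separated and $I_a(A)\le J$ for all open $a$. Initially $r=1$ and $J=\epsilon$. In a round, do the following independently in each cube $B$ of that colour, starting from the same matrix.

* Mark each active site of $B$ with probability $5\theta$. *Keep* the marked sites that have no other marked site at distance less than $2r$. Let $H$ consist of the remaining active sites of $B$.
* Check that $I_a(\text{kept sites})\le J/4$ for all open $a\in B$, and that $\sum_{b\notin H}c_{ab}\ge\theta$ for all $a\in H$.
* If so, apply Proposition 3.2(α) with $h=0$ and with $2J$ in place of $J$.
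* If the check fails or $Y\ne H$, the cube *fails*, and all its open sites are frozen.

Combine the closings by Lemma 3.4.

A site has at most $5^d$ competitors, so it is kept with probability between $4\theta$ and $5\theta$. The two sums being checked thus have means at most $10\theta J$ and at least $3\theta$. By the bounded differences inequality, their fluctuations are sub-Gaussian on the scales $C\epsilon^{1.4}$ and $C\epsilon^{0.4}$. Hence, given the past, the cubes of a round fail independently, each with probability at most $2e^{-\xi}$.

Each round increases $I_a(A)$ by at most $7\sqrt\kappa J$. Some cube contains the ball of radius $\ell$ around $a$, and its round first reduces $I_a(A)$ to $J/4$ plus a negligible amount. Choose $\kappa$ with $7\cdot8^d\sqrt\kappa\le1/5$. After the pass, $A$ is $2r$-separated, and $J$ can be replaced by $\max(J/2,\epsilon^{1.3})$. Each round multiplies the range by at most $\xi^6$ and changes the traced form by a factor $1\pm C\epsilon^{1/8}$.

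After $\log_2(1/\epsilon)$ passes we have $J=\epsilon^{1.3}$ and range $\tilde R=R^{C\log\xi}$. Continue until $r\ge\tilde R^{20}$. Then freeze every active site within $r/3$ of a frozen one. Each frozen site causes at most one such addition.

A remaining active site $a$ is now at distance at least $r/3$ from every other open site $b$. When the range was $\tilde R$, the entry $M_{ab}$ had modulus at most $\epsilon$. Since then it has changed by at most $2\xi^3\epsilon^{0.65}$ per round. With at most $\xi$ rounds, $c_{ab}\le\epsilon^{1.2}$. By (3.3), the flatness is now $\epsilon^{1.2}$. The same count shows that (H2) held throughout.

At most $6\beta_k^2$ epochs bring the flatness to some $\epsilon\in[\epsilon_{k+1}^{14},\epsilon_{k+1}^{11}]$. Each epoch replaces $R$ by $R^{C\log^2\xi}$, so $\log\log R$ never exceeds $8\beta_k^3$. Thus $r,R\le\ell^{1/4}$ throughout, and the total number of rounds is at most $\log\ell\le\xi$, as assumed. The accumulated form error is at most $C\xi\epsilon_k^{1/8}$, so (H1) also held throughout.

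**Step 2: closing frozen clusters.** Link frozen sites at distance at most $6\ell$, and call the components *clusters*. A cluster is *small* if it has at most $N=R_k^{2d}$ sites.

For each small cluster choose $Y$ by Lemma 3.3, with $K=e^{N^2}$. Close $Y$ if $\|\mathcal G_Y\|\le K$ and an independent coin, with failure probability $\varpi_k=R_{k+8}^{-1}$, succeeds. Otherwise freeze all of $Y$ and call it a *packet*. Only the fact of failure enters the history. Again combine the closings by Lemma 3.4.

Older packets have diameter at most $R_k$, so each lies in one cluster and is never split. By induction, the conditional law of the open phases is therefore a product over maximal packets, and is uniform elsewhere. This gives 4.

By Bayes' rule, a failure at level $i$ multiplies the conditional density by at most $1/\varpi_i$. A small cluster contains at most $N$ failures from each earlier level. So the density on $Y$ is at most $R_{k+8}^N\le e^{N^2/8}$. By (3.6), the present attempts fail independently, each with conditional probability at most $2\varpi_k$.

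By Lemmas 3.3 and 3.4, the new flatness is $\epsilon^{1/11}\le\epsilon_{k+1}$, and the new range is at most $R_{k+1}$. The form error of this step is $CN^d\epsilon^{1/70}$. The error of the whole level is thus at most $\epsilon_k^{1/10}$, which gives 2.

By (2.2), the total weighted resolvent is bounded by $\prod(CK')^2$, where $K'$ runs over the resolvent bounds of all rounds and all cluster steps. The thinning contributes at most $\xi^{C\log\ell}$ and the cluster step at most $Ce^{2N^2}$. This gives 1.

**Step 3: sparseness.** For later use, assume only that $F_k$ is $(q,R_k)$-sparse with $e^{-\xi}\le q\le R_{k+2}^{-1}$. Consider four events in the ball of radius $\ell^3$ around a point $x$:

* (i) a cube meeting the ball fails;
* (ii) $F_k$ meets the ball;
* (iii) the ball contains at least $R_k$ points of $F_k$ at mutual distances at least $R_k$;
* (iv) an attempt of Step 2 meeting the ball fails.

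Take $m$ centres at mutual distances at least $R_{k+1}$. By union bounds, the probabilities that one given event occurs at all of them are at most, respectively,
$$(\ell^Ce^{-\xi})^m,\qquad(\ell^Cq)^m,\qquad(\ell^Cq)^{R_km}\le e^{-\xi m},\qquad(\ell^C\varpi_k)^m .$$

If $x$ is frozen after Step 1, then (i) or (ii) occurs. If neither (i) nor (iii) occurs, the ball of half the radius contains at most $2^{6\beta_k^2}R_k(3R_k)^d\le N$ frozen sites, so the cluster of $x$ is small. By the pigeonhole principle, after Step 1,
$$F\text{ is }(q^{1/3},R_{k+1})\text{-sparse},\qquad\mathbb P(x\text{ lies in a cluster that is not small})\le e^{-\xi/3}. \tag{3.7}$$
If $x\in F_{k+1}$, then (i), (iii) or (iv) occurs. So $F_{k+1}$ is $(\varpi_k^{1/4},R_{k+1})$-sparse, which proves 3. ∎

### 3.5 Green's function

Let $0<z<1$ and $\eta=1-z^2$. Add terminals $\partial=\{\tilde x:x\in\mathbb Z^d\}$ and consider the symmetric unitary
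$$\mathbf S=\begin{pmatrix}zS&\sqrt\eta\\ \sqrt\eta&-z\bar S\end{pmatrix}.$$
Close a subset of $\mathbb Z^d$, and let $Z$ equal $D_\omega$ there and $0$ elsewhere. The resulting matrix $\mathbf M$ has a block $M$ on $V$ with $\|M\|\le z$. Its other blocks are
$$\mathbf M_{a\tilde x}=\sqrt\eta\,[(1-zSZ)^{-1}]_{ax},\qquad T=\mathbf M_{\partial\partial}=-z\bar S+\eta Z(1-zSZ)^{-1}.$$
Every closing has $\|\mathcal G\|\le2/\eta$. By (3.1), all these matrices have range $\eta^{-2}$ when $\eta$ is small.

Put $\rho_x(Z)=2{\rm Re}[(1-zSZ)^{-1}]_{xx}-1$. The identity $1-(zSZ)^*(zSZ)=1_V+\eta1_{V^c}$ gives
$$\sum_{a\in V}c_{a\tilde x}+\|(T+z\bar S)e_x\|^2=\eta\rho_x(Z). \tag{3.8}$$
Write $\rho_x$ and $T_\omega$ when $Z=D_\omega$. By analyticity, averaging $\rho_x$ over independent uniform phases replaces them by zero. In particular $\mathbb E\rho_x=1$.

**The prepared state.** Choose $k$ with $R_k^2\le\log(1/\eta)<R_{k+1}^2$. Starting from level $k$, perform Step 1 of levels $k$, $k+1$ and $k+2$, omitting Step 2. Write $\ell=\ell_{k+2}$ and $Q=[-\eta^{-5},\eta^{-5}]^d$.

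Three applications of (3.7) show that a given site is frozen with probability at most $R_{k+4}^{-1}$. They also show that all clusters meeting $Q$ are small, outside an event of probability $\eta^{10d}$.

The total weighted resolvent is at most $e^{2R_k}=\eta^{-o(1)}$, and also $R_{k+3}=\eta^{-o(1)}$. Now close the same sites in $\mathbf S$. By a Neumann series, the blocks $M$ and $T$ differ by $\eta^{1-o(1)}$ from the undamped matrix and from $-z\bar S$, respectively. The off-diagonal blocks are of size $\eta^{1/2-o(1)}$. These bounds hold in the weighted norms with $|q|\le\ell^{-1/4}$.

Next close the clusters meeting $Q$ by Lemmas 3.3 and 3.4. No test is needed, since $\|\mathcal G_Y\|\le2/\eta\le K$. The resulting *prepared state* has the following properties.

* (P1) It has flatness $\epsilon_{k+3}$ and range $R_{k+3}$. All open sites in $Q$ are active, with conditionally independent uniform phases.
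* (P2) For $i\le k$, $\mathcal E_M$ is within $1\pm2\delta_i$ of $\mathcal E_i^V$.
* (P3) Let $E$ be the $2\ell$-neighbourhood of the clusters just closed, so $\mathbb P(x\in E)\le\ell^C/R_{k+4}$. For $x\notin E$,
$$c_{a\tilde x}\le\eta^{1-o(1)}e^{-|a-x|/R_{k+3}},\qquad\sum_ac_{a\tilde x}=\eta(\rho_x(Z)+o(1)).$$
* (P4) $|(T+z\bar S)_{xy}|\le\eta^{1-o(1)}e^{-|x-y|/R_{k+3}}$, unless $x,y\in E$ and $|x-y|\le\ell^2$.

For $x\in Q/2$, the phases outside $Q$ have exponentially small influence. Hence $\rho_x(Z)=\mathbb E(\rho_x\mid\text{history})+o(1)$.

Finally, Proposition 3.2(β) applies to any set $H$ of open sites in $Q$, with parameters $\epsilon_{k+3}$, $\xi_{k+3}$ and length $\eta^{-5}$.

**Lemma 3.6.** *As $\eta\to0$, $\rho_x$ converges in $L^1(\mathbb P)$ to a stationary ergodic field $\rho^*_x$ of mean $1$.*

**Proof.** Let $\Lambda\ni0$ be finite. Closing $\Lambda^c$ in $zS$ gives a contraction $M_\Lambda(z)$, analytic in $z$ and independent of the phases in $\Lambda$. By Fatou's theorem and rotation invariance, it almost surely has a limit $M_\Lambda$ as $z\uparrow1$. Therefore
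$$\rho_0\to\rho^*_0=2{\rm Re}[(1-M_\Lambda D_\omega|_\Lambda)^{-1}]_{00}-1\quad\text{almost surely}.$$
This is a ratio of trigonometric polynomials in the phases of $\Lambda$. It vanishes for almost all of those phases or for almost none. Thus $\{\rho_0^*>0\}$ is a tail event up to a null set, and has probability $0$ or $1$.

Now run the construction with one change: the origin is always marked, and its competitors are unmarked. This alters at most $5^d$ marks in a cube and affects none of the estimates. By (3.7), with probability at least $1/2$ the origin is never frozen or included in a set $Y$ of Lemma 3.3.

In the prepared state, close all other sites of $Q$ by Proposition 3.2. Lemma 3.1 then gives $|M_{\{0\}}(z)|^2\le3\kappa+o(1)$ with probability at least $1/3$. By the zero–one law, $|M_{\{0\}}|<1$ almost surely. So $\rho_0^*$ is a Poisson kernel in $\omega_0$, and $\mathbb E\rho_0^*=1$. Scheffé's lemma gives convergence in $L^1$. ∎

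### 3.6 Proof of Theorem 2.1

Let $\Sigma_i$ be the homogenized matrix of the classical network $\mathcal E_i$, as defined in Appendix A.2. For $i=0$ it is the matrix $\Sigma_0$ of Section 2.

Let $\varphi\in C_c^\infty(\mathbb R^d)$ be real with $|\varphi|\le1$. Put $\phi_x=\varphi(\lambda x)$, where $\lambda\in\{\eta^{1/2},\eta^2\}$. Define
$$p^\eta=\eta\sum_{n\ge0}z^{2n}p_n,\qquad\mathcal F_\eta=\lambda^{d-2}\,\frac\eta2\sum_{x,y}p^\eta(x-y)(\phi_x-\phi_y)^2,$$
$$\mathcal J(\Sigma)=\inf_u\int\tfrac12\nabla u\cdot\Sigma\nabla u+(u-\varphi)^2=\int\frac{q\cdot\Sigma q}{2+q\cdot\Sigma q}\,|\hat\varphi(q)|^2\frac{dq}{(2\pi)^d}.$$

**Proposition 3.7.** *Fix $i$ and let $\eta\to0$. For $\lambda=\eta^{1/2}$,*
$$\mathcal J((1-2\delta_i)\Sigma_i)\le\liminf\mathcal F_\eta\le\limsup\mathcal F_\eta\le\mathcal J((1+2\delta_i)\Sigma_i).$$
*For $\lambda=\eta^2$, $\ \limsup\mathcal F_\eta\le\frac{1+2\delta_i}2\int\nabla\varphi\cdot\Sigma_i\nabla\varphi$.*

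**Proof.** We have $T_\omega=-z\bar S+\eta\sum_nz^nU_\omega^nD_\omega$. Terms of different degree in the phases are orthogonal, so
$$\mathbb E\,\mathcal E_{T_\omega}(\phi)=z^2\mathcal E_S(\phi)+\lambda^{2-d}\mathcal F_\eta . \tag{3.9}$$

In the prepared state, apply Proposition 3.2 to $H=V\cap Q$, with $h=\phi$ on both $V$ and $\partial$. Afterwards, the open sites lie outside $Q$, and their coupling to the support of $\phi$ is exponentially small. Conclusion 3 therefore gives
$$\mathcal E_{T_\omega}(\phi)=\inf_f\mathcal E_{\mathbf M}(f,\phi)+o(1)\big(\mathcal E_{\mathbf M}(\phi,\phi)+\eta^{-o(1)}\big), \tag{3.10}$$
where
$$\mathcal E_{\mathbf M}(f,\phi)=\mathcal E_T(\phi)+\mathcal E_M(f)+\sum_{a,x}c_{a\tilde x}(f_a-\phi_x)^2 .$$
The exceptional events have probability $O(\eta^{10d})$. They do not affect expectations, because $\mathcal E_{T_\omega}(\phi)\le C\lambda^{-d}$.

By (P3) and (P4), $\mathbb E|\mathcal E_T(\phi)-\mathcal E_S(\phi)|=o(\lambda^{2-d})$. So the first term cancels against (3.9). It remains to estimate the other two.

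*Upper bound.* Take $u\in C_c^\infty$, with $u=\varphi$ if $\lambda=\eta^2$. Let $f$ be the test function of Lemma A.1(1). By (P2), $\mathcal E_M(f)\le(1+2\delta_i)\mathcal E_i(f)$.

In the last sum, only pairs with $|a-x|\le R_{k+3}\log^2(1/\eta)$ matter. For these, $f_a=u(\lambda x)+O(\lambda\eta^{-o(1)})$. By (3.8), $\mathbb E\sum_ac_{a\tilde x}\le\eta(1+o(1))$. So the expectation of that sum is at most
$$\eta\sum_x(u-\varphi)^2(\lambda x)+o(\lambda^{2-d}).$$
The same estimates give $\mathbb E\,\mathcal E_{\mathbf M}(\phi,\phi)=O(\lambda^{2-d})$, so the error in (3.10) is $o(\lambda^{2-d})$ in mean. Optimizing over $u$ proves both upper bounds.

*Lower bound.* Let $\lambda=\eta^{1/2}$ and $L<\infty$. Put
$$w_x=1_{x\notin E}\,\mathbb E(\rho_x\wedge L\mid\text{history}).$$
By Lemma 3.6 and the ergodic theorem, the averages of $w$ over rescaled cubes converge in probability to $m_L=\mathbb E(\rho_0^*\wedge L)$. Every sequence $\eta\to0$ thus has a subsequence along which $w(\cdot/\lambda)\to m_L$ weak-$*$, almost surely.

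Consider near-minimizers $f$ of energy $O(\lambda^{2-d})$. Using (P2), extend $f$ nearly optimally to $V_i$, and then to $\mathbb Z^d$. Then $\mathcal E_S(f)=O(\lambda^{2-d})$. By Sobolev and Rellich, the rescaled functions converge in $L^2_{\rm loc}$ to some $u$ along a further subsequence. Lemma A.1(2) gives
$$\liminf\lambda^{d-2}\mathcal E_M(f)\ge\tfrac{1-2\delta_i}2\int\nabla u\cdot\Sigma_i\nabla u .$$

In the last sum keep only $x\in(Q/2)\setminus E$. By (P3) and (3.2), we may replace $f_a$ by $f_x$ at a cost $o(\lambda^{2-d})$. Moreover $\sum_ac_{a\tilde x}\ge\eta(w_x-o(1))$. The rescaled sum therefore has lower limit at least $m_L\int(u-\varphi)^2$. Apply Fatou's lemma, and let $L\to\infty$, so that $m_L\to1$. ∎

Since $\varphi$ is arbitrary, Proposition 3.7 gives $(1-2\delta_i)\Sigma_i\le(1+2\delta_{i'})\Sigma_{i'}$ for all $i,i'$. Hence $\Sigma_i$ converges to a matrix $\Sigma$ within $1\pm2\delta_0$ of $\Sigma_0$. Note that $\delta_0=W^{-\gamma/36}$, and that $\Sigma_0>0$ by (c).

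Assumption (b) gives the ballistic bound $\sum_x|x|^4p^\eta(x)=O(\eta^{-4})$. So for $\lambda=\eta^2$ we may replace $1-\hat p^\eta$ in $\mathcal F_\eta$ by its quadratic Taylor term. Taking $\varphi$ radial gives
$$\limsup_{\eta\to0}\eta\sum_x|x|^2p^\eta(x)\le{\rm tr}\,\Sigma .$$

Each $p_n$ is even, because $U_\omega^nD_\omega$ is symmetric. The functions $\hat p^\eta(\sqrt\eta\,q)$ are thus real, even and equicontinuous. The case $\lambda=\eta^{1/2}$ and Fatou's lemma now give
$$\hat p^\eta(\sqrt\eta\,q)\to\frac1{1+q\cdot\Sigma q/2},\qquad\eta\sum_x|x|^2p^\eta(x)\to{\rm tr}\,\Sigma . \tag{3.11}$$

It remains to remove the time average. On covariant operators, the norm $\|A\|_2^2=\mathbb E\sum_x|A_{x0}|^2$ is invariant under left and right multiplication by covariant unitaries. Put
$$g_n(q)=\|e^{iq\cdot X}U_\omega^ne^{-iq\cdot X}-U_\omega^n\|_2=(2-2\hat p_n(q))^{1/2},$$
$$\sigma_n=\|[X,U_\omega^n]\|_2=\Big(\sum_x|x|^2p_n(x)\Big)^{1/2}.$$
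The Leibniz rule gives $|\sigma_{n+m}-\sigma_n|\le\sigma_m$ and $|g_{n+m}-g_n|\le g_m\le|q|\sigma_m$. Average $\sigma_n\le\sigma_m+\sigma_{n+m}$ over $m\le n$ and use (3.11). This gives $\sigma_n^2=O(n)$.

Consequently $t\mapsto\hat p_{\lfloor tn\rfloor}(q/\sqrt n)$ and $t\mapsto\sigma^2_{\lfloor tn\rfloor}/n$ are asymptotically equicontinuous, and bounded by a constant times $1+t$. By (3.11) with $\eta=s/n$, their Laplace transforms converge to those of $e^{-tq\cdot\Sigma q/2}$ and $t\,{\rm tr}\,\Sigma$. So they converge pointwise, in particular at $t=1$.

Finally, weak convergence together with convergence of the second moment gives uniform integrability. Hence the full covariance matrix converges. ∎

## A Appendix

### A.1 Proof of (3.3)

Since $\hat\Theta=1+\hat P+\hat P^2/(1-\hat P)$, assumption (c) gives
$$|\Theta(x)-\delta_{x0}|\le W^{-\gamma}+C\sum_yP(y)^2+C\int_{|p|\le1/W}\frac{dp}{W^2|p|^2}\le CW^{-\gamma}.$$

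For the decay, cut the Fourier integral smoothly at $|p|\approx s\le1$. The inner part is $O(s)$, as $d\ge3$. On the outer part integrate by parts once, using $|\nabla\hat P|\le CW$. This gives $CWs^{-4}/|x|$. Take $s=|x|^{-1/5}$.

### A.2 Homogenization of the classical networks

This is the standard corrector argument [K]. Let $c_{ab}$ be the conductances of $M_i$, extended by zero, and let $\langle\cdot\rangle$ be the expectation per lattice site. Define
$$q\cdot\Sigma_iq=\inf_\chi\Big\langle\sum_bc_{ab}\big(q\cdot(b-a)+\chi_b-\chi_a\big)^2\Big\rangle,$$
where $\chi$ runs over bounded stationary fields.

**Lemma A.1.**

1. *For $u\in C_c^\infty$ and $\delta>0$ there is a bounded stationary vector field $\chi$ such that $f_a=u(\lambda a)+\lambda\chi_a\cdot\nabla u(\lambda a)$ satisfies*
$$\limsup_{\lambda\to0}\lambda^{d-2}\,\mathbb E\,\mathcal E_i(f)\le\tfrac12\int\nabla u\cdot\Sigma_i\nabla u+\delta .$$
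2. *Almost surely, whenever $\lambda^{d-2}\mathcal E_S(f_\lambda)$ is bounded and $f_\lambda(\cdot/\lambda)\to u$ in $L^2_{\rm loc}$,*
$$\liminf_{\lambda\to0}\lambda^{d-2}\mathcal E_i(f_\lambda)\ge\tfrac12\int\nabla u\cdot\Sigma_i\nabla u .$$

**Proof.** For 1, take near-minimizers for the coordinate directions and expand $u$, using the exponential decay of $c_{ab}$.

For 2, let $g_{ab}=-g_{ba}\in\mathbb R^d$ be the limit of the minimizing fields $b-a+\chi_b-\chi_a$ in the weighted $L^2$ norm. Orthogonality gives $\sum_bc_{ab}g_{ab}=0$ and
$$\Big\langle\sum_bc_{ab}\,g_{ab}g_{ab}^T\Big\rangle=\Big\langle\sum_bc_{ab}\,g_{ab}(b-a)^T\Big\rangle=\Sigma_i .$$
For $v\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ put $h_{ab}=\frac\lambda2g_{ab}\cdot(v(\lambda a)+v(\lambda b))$. Completing the square and summing by parts,
$$\mathcal E_i(f)\ge-\lambda\sum_{a,b}f_a\,c_{ab}\,g_{ab}\cdot(v(\lambda b)-v(\lambda a))-\tfrac12\sum_{a,b}c_{ab}h_{ab}^2 .$$
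By the ergodic theorem and the strong convergence of $f_\lambda$, the right side times $\lambda^{d-2}$ tends to $\int\nabla u\cdot\Sigma_iv-\frac12v\cdot\Sigma_iv$. Optimize over a countable dense family of $v$. ∎

## References

[B] M. Büttiker, Role of quantum coherence in series resistors, Phys. Rev. B 33 (1986).

[BDH] A. Black, R. Drogin, F. Hernández, Self-consistent equations and quantum diffusion for the Anderson model, preprint (2025).

[BK] J. Bricmont, A. Kupiainen, Random walks in asymmetric random environments, Commun. Math. Phys. 142 (1991).

[DSZ] M. Disertori, T. Spencer, M. Zirnbauer, Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model, Commun. Math. Phys. 300 (2010).

[EK] L. Erdős, A. Knowles, Quantum diffusion and eigenfunction delocalization in a random band matrix model, Commun. Math. Phys. 303 (2011).

[ESY] L. Erdős, M. Salmhofer, H.-T. Yau, Quantum diffusion for the Anderson model in the scaling limit, Ann. Henri Poincaré 8 (2007).

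[FGP] S. Fishman, D. Grempel, R. Prange, Chaos, quantum recurrences, and Anderson localization, Phys. Rev. Lett. 49 (1982).

[FS] J. Fröhlich, T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, Commun. Math. Phys. 88 (1983).

[HJS] E. Hamza, A. Joye, G. Stolz, Dynamical localization for unitary Anderson models, Math. Phys. Anal. Geom. 12 (2009).

[J] A. Joye, Random time-dependent quantum walks, Commun. Math. Phys. 307 (2011).

[JM] A. Joye, M. Merkli, Dynamical localization of quantum walks in random environments, J. Stat. Phys. 140 (2010).

[K] S. M. Kozlov, The method of averaging and walks in inhomogeneous environments, Russian Math. Surveys 40 (1985).

[KS] Y. Kang, J. Schenker, Diffusion of wave packets in a Markov random potential, J. Stat. Phys. 134 (2009).

[KSa] R. Kyng, S. Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, FOCS (2016).

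[O] OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026).

[Sa] C. Sabot, On a strange similarity between the $H^{2|2}$-model and the Anderson model with Cauchy potential, arXiv:2611.27863.

[Si] B. Simon, Schrödinger operators in the twenty-first century, in Mathematical Physics 2000, Imperial College Press (2000).

[T] J. Tropp, Freedman's inequality for matrix martingales, Electron. Commun. Probab. 16 (2011).

[YYY] F. Yang, H.-T. Yau, J. Yin, Delocalization and quantum diffusion of random band matrices in high dimensions I, preprint (2021).
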